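\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}

\title{Stable discretely self-similar blowup of wave maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

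\begin{document}

\begin{abstract}
We study equivariant wave maps from $(d+1)$-dimensional Minkowski space to a round sphere. For all large $d$ and every equivariance degree $\ell\geq d^2$, we construct a smooth discretely self-similar blowup solution and prove that it is asymptotically stable in its equivariance class. In the same range the self-similar ground state is not mode stable. The construction also gives stable equivariant blowup for wave maps into hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}

A wave map is a critical point $U$ of the action
\[ \int_{\R^{1,d}}\langle\partial^\mu U,\partial_\mu U\rangle \]
among maps from Minkowski space to a Riemannian manifold. For $d\geq3$ the problem is energy supercritical. The central question is then what a singularity looks like when it is stable under perturbations of the data.

Take the round sphere $\mathbb S^n$ as the target. Let $Y:\mathbb S^{d-1}\to\mathbb S^{n-1}$ be a map whose components are spherical harmonics of degree $\ell$. Such a map exists for every $\ell$: take a suitably normalized orthogonal basis of these harmonics. The $\ell$-equivariant map $U(t,r\omega)=(Y(\omega)\sin\psi(t,r),\cos\psi(t,r))$ is a wave map exactly when
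\begin{equation}\label{eq:sphere}
\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\Lambda\frac{\sin\psi\cos\psi}{r^2}=0,\qquad \Lambda=\ell(\ell+d-2),
\end{equation}
see \cite{CST}. In the co-rotational case $\ell=1$, Eq.~\eqref{eq:sphere} has an explicit self-similar ground state \cite{Sha,TS,BB}, and numerical experiments indicate that it describes generic blowup \cite{BCT,BB}. Its mode stability was proved by Costin, Donninger and Xia \cite{CDX} for $d=3$ and by Costin, Donninger and Glogi\'c \cite{CDG} for all $d$. Nonlinear stability was established in \cite{Don,ChDG,Glo}, and without symmetry in \cite{DM}. For $d=3$, self-similar solutions exist for every $\ell$, and their known properties parallel those for $\ell=1$ \cite{Biz,DA}. All this suggests that stable blowup in \eqref{eq:sphere} is always self-similar and is governed by the ground state.

The present paper shows that this picture is false in high dimensions and high equivariance classes. There the ground state is mode unstable, and an open set of data blows up along a \emph{discretely self-similar} solution, one that is periodic in $\log(T-t)$ in similarity coordinates.

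Discrete self-similarity is familiar from the threshold of gravitational collapse \cite{Cho,RT}. It also occurs for defocusing wave systems \cite{Tao} and, by a computer-assisted proof, for the scalar defocusing equation \cite{CIP}. The closest earlier result is due to Glogi\'c, Hilditch and Wallauch \cite{GHW}, who found explicit discretely self-similar solutions, one of them stable, for a modification of the wave maps equation with values in $\mathbb S^1$. We are not aware of an earlier example, stable or not, for wave maps into a round sphere. Our solutions are not explicit, and the proofs use no computer assistance.

\section{Blowup stability problem}

Only the behavior of the target near one point will matter. We therefore work with
\begin{equation}\label{eq:main}
\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\Lambda\frac{g(\psi)}{r^2}=0,\qquad g(\psi)=\psi-\sum_{m\geq3\text{ odd}}g_m\psi^m,
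\end{equation}
where $g$ is real-analytic near $0$ and $g_3\neq0$. Put $\vs=\operatorname{sign}g_3$. A target with metric $d\psi^2+G(\psi)^2d\omega^2$ gives $g=GG'$, and $\frac32g_3$ is its curvature at the pole. Thus $\vs=1$ for the sphere and $\vs=-1$ for hyperbolic space.

\subsection{Self-similar and discretely self-similar solutions}
Set $\psi=r^\ell w$ and $D=d+2\ell$, and view $w$ as a radial function of $x\in\R^D$. Then \eqref{eq:main} becomes
\begin{equation}\label{eq:w}
w_{tt}-\Delta w=\mathcal G(x,w):=\Lambda\sum_m g_m|x|^{(m-1)\ell-2}w^m ,
\end{equation}
and $\mathcal G$ is smooth. We call $\psi$ \emph{regular} where $w$ is smooth. The map $U$ is then smooth as well.

We seek solutions that are regular in the closed backward cone
\[ \Gamma=\{t<0,\ r\leq -t\}. \]
Such a solution is \emph{self-similar} if $\psi=f(\rho)$ with $\rho=r/|t|$. It is \emph{discretely self-similar} if it is not self-similar but $\psi(Lt,Lr)=\pm\psi(t,r)$ for some $L>1$.

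\begin{definition}
The \emph{ground state} is the self-similar solution, regular in $\Gamma$, for which $\lim_{\rho\to0}\rho^{-\ell}f(\rho)$ has the least positive value. A number $\la$ is an \emph{eigenvalue} of $f$ if the linearization of \eqref{eq:main} at $f$ has a nonzero solution $|t|^{-\la}u(\rho)$ that is regular in $\Gamma$.
\end{definition}

Time translation always produces the eigenvalue $1$. Mode stability, as in \cite{CDG}, requires that there be no other eigenvalue with $\Re\la\geq0$.

\subsection{Stability}
Fix an integer $k>D/2$, and let $\HH$ be the space of radial pairs in $H^k\times H^{k-1}(\mathbb B^D)$. A solution in the cone with tip $(T,0)$ is described by the curve
\[ w[t]_T=\Big((T-t)^\ell w\big(t,(T-t)\,\cdot\big),\ (T-t)^{\ell+1}w_t\big(t,(T-t)\,\cdot\big)\Big)\in\HH . \]
We write $w[t]$ when $T=0$. Self-similar solutions give constant curves, and discretely self-similar ones give curves periodic in $\log|t|$. The main results are as follows.

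\begin{thm}\label{thm:exist}
There are $d_0,c>0$, depending only on $g$, such that the following holds for $d\geq d_0$ and $\ell\geq d^2$. Eq.~\eqref{eq:main} has a real solution $\psi_*=r^\ell w_*$, regular in $\{t<0,\ r\leq R|t|\}$ for some $R>1$, with
\[ \psi_*(Lt,Lr)=\vs\,\psi_*(t,r),\qquad |L-3|\leq e^{-cd},\qquad \sup|\psi_*|\leq e^{-cd}. \]
The function $|t|^\ell w_*(t,0)$ is not constant. In particular, $\psi_*$ is discretely self-similar.
\end{thm}

\begin{thm}\label{thm:stab}
In the setting of Theorem \ref{thm:exist}, let $(f_0,f_1)$ be real radial data for which
\[ \delta=\big\|(f_0,f_1)-(w_*,\partial_tw_*)|_{t=-1}\big\|_{H^k\times H^{k-1}(\mathbb B^D_R)} \]
is sufficiently small. Then there are $T,\mu$ with $|T|+|\mu-1|\lesssim\delta$ such that the solution of \eqref{eq:w} with these data at $t=-1$ exists in $\{-1\leq t<T,\ r\leq T-t\}$ and satisfies
\[ \big\|w[t]_T-w_*[\mu(t-T)]\big\|_{\HH}\lesssim\delta\,(T-t)^{1/3}. \]
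\end{thm}

\begin{thm}\label{thm:ground}
Let $g_3>0$, $n_0\in\mathbb N$ and $\delta>0$. If $d$ is sufficiently large and $\ell\geq d^2$, then the ground state exists and has an eigenvalue within distance $\delta$ of each of the points
\[ 1+\frac{2\pi i j}{\log3},\qquad j\in\Z,\quad |j|\leq n_0 . \]
In particular, it is not mode stable.
\end{thm}

Cut off the data of $w_*$ outside $\mathbb B^D_R$ and use finite speed of propagation. Theorem \ref{thm:stab} then gives a nonempty open set of smooth, compactly supported equivariant data that blow up in finite time. For these data $(T-t)^\ell w(t,0)$ has no limit as $t\to T$, so the blowup is not asymptotically self-similar. Inside the cone the map stays in a small geodesic ball. This applies to hyperbolic space too, whereas the negatively curved targets with blowup in \cite{CST,DG,Wei} have variable curvature.

The scope of the results is limited in three ways. Stability is proved within the equivariance class. We do not compute $d_0$. Nothing is claimed about $\ell=1$, so the conjecture of \cite{BCT,BB} on generic co-rotational blowup is not decided here.

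\section{The frequency problem}

We recast \eqref{eq:main} as an equation for the distribution of frequencies in a superposition of growing exponentials.

\subsection{Interlude on frequency tripling}
This subsection is only motivation. The linear part of \eqref{eq:main} has solutions proportional to $e^{\si t}$. The cubic term turns three of them into one with frequency $\si_1+\si_2+\si_3$. For large $d$ and $\ell$ this process is exponentially efficient, and it strongly favors $\si_1=\si_2=\si_3$. Hence the amplitudes at the frequencies $3^j$ approximately obey $a_{j+1}=\vs a_j^3$, in units that are exponentially small in $d$.

The orbit $a_j=\vs^j$ gives a lacunary series that is discretely self-similar. This orbit is unstable, since a relative error $\delta$ at the first step becomes the factor $e^{3^j\delta}$ at step $j$. But that factor is exactly the effect of a time translation. So the instability only moves the blowup time.

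The equation for the frequencies resembles a coagulation equation with a kernel concentrated near the diagonal. For such equations, instability of self-similar solutions and aggregation in geometrically spaced peaks were studied in \cite{HNV,BNV}. No result from that theory is used below.

\subsection{The frequency problem}
From now on $\ell\geq d^2$ and $d$ is large. Constants $C,c$ depend only on $g$, while constants implicit in $\lesssim$ may depend on everything that is fixed. Put
\[ \ka=\frac{d-1}2,\quad \nu=\ell+\frac{d-2}2,\quad N=\frac{\nu^2}{2\ka},\quad \theta=\ka^{-2},\quad \eta=\sqrt{16/27}, \]
\[ S=\{\si\neq0:|\arg\si|\leq\theta\},\qquad P=\{\si\in S:|\si-1|\leq\tfrac1{10}\}. \]
In terms of modified Bessel functions, define
\[ \varphi(z)=\Big(\frac ez\Big)^\ka\sqrt{2\pi Nz}\,e^{-Nz}I_\nu(Nz),\qquad
\tilde\varphi(z)=\Big(\frac ze\Big)^\ka\sqrt{\frac{2Nz}\pi}\,e^{Nz}K_\nu(Nz). \]
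The function $e^{N\si(t+r)}\varphi(\si r)$ is a regular solution of the linear part of \eqref{eq:main}. We have $|\varphi(z)|\lesssim|z|^\ell$ on $S$, and $z^{-\ell}\varphi(z)\to c_0>0$ as $z\to0$.

The Green function built from $I_\nu$ and $K_\nu$ shows that the source $\Lambda r^{-2}e^{N\si(t+r)}f(r)$ produces the solution
\begin{equation}\label{eq:green}
e^{N\si(t+r)}\varphi(\si r)\int_0^\infty\frac{\Lambda\,\tilde\varphi(\si s)}{2N\si s^2}E(\si;r,s)f(s)\,ds .
\end{equation}
Here $E=1$ for $r\leq s$, and $E=\frac{K_\nu}{I_\nu}(N\si r)\big/\frac{K_\nu}{I_\nu}(N\si s)$ for $r>s$. Accordingly, for $\si_1,\dots,\si_m\in S$ with sum $\si$, we set
\[ J(\si_1,\dots,\si_m;s)=\frac{\Lambda\,\tilde\varphi(\si s)}{2N\si s^2}\prod_{i=1}^m\varphi(\si_is), \]
\[ J_*=\int_1^{3/2}J(1,1,1;s)\,ds,\qquad M(\si)=\frac1{J_*}\int_1^{3/2}J(\si,1,1;s)\,ds . \]
The function $M$ is holomorphic for $\Re\si>0$, and $M(1)=1$. Write $z_i=\si_is$ and $z=\si s$, and let
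\[ \Omega=\{(z_1,z_2,z_3)\in S^3:|z_i-\tfrac43|\leq\tfrac1{20}\text{ for all }i\}. \]
The following lemma is proved in \S\ref{sec:app}.

\begin{lem}\label{lem:kernel}
There are an absolute constant $q\in(\eta,1)$, functions $B(z_1,\dots,z_m)\geq0$ symmetric in their arguments, and a function $\Phi_*$ with $0\leq\Phi_*(y)\leq C\min(y^3,y^{-1})$ and $\sup\Phi_*\to1$ as $d\to\infty$, such that the following hold for odd $m\geq3$.
\begin{enumerate}
\item[(a)] $|\varphi(z)|\leq2\Phi_*(|z|)^\ka$, $\ |E|\leq2e^{-2N(r-s)_+\Re\si}$, and $|J|\leq2^{m+1}\ka B^\ka/(|\si|s^2)$.
\item[(b)] If $z_1$ has the largest modulus, then $B\leq m\prod_{i\geq2}\Phi_*(|z_i|)$.
\item[(c)] $\eta^{m-1}B\leq q^m$ unless $m=3$ and $(z_i)\in\Omega$. In that case $\eta^2B\leq1+C/\ka$.
\item[(d)] For $m=3$ and $\frac12\leq|z_i|\leq2$,
\[ J=\frac{\ka}{\si s^2}B_0(|z_1|,|z_2|,|z_3|)^\ka\big(1+O(\ka^{-1})\big), \]
where $B_0$ is smooth, independent of $d$ and $\ell$, and attains its maximum $\eta^{-2}$ only at $(\frac43,\frac43,\frac43)$.
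\item[(e)] $c\sqrt\ka\leq\eta^{2\ka}J_*\leq C\ka$, and $|M|\leq\frac32$ on $P$.
\end{enumerate}
\end{lem}

We fix the unit of amplitude and two exponentially small numbers:
\[ \ve=(|g_3|J_*)^{-1/2}\leq\eta^\ka,\qquad \varpi=q^{\ka/2},\qquad\gamma=q^{\ka/4}. \]
Let $|L-3|\leq\frac1{20}$ and $S_j=\{\si\in S:\frac12L^j\leq|\si|<\frac12L^{j+1}\}$ for $j\in\Z$. A \emph{spectrum} is a Borel family $b=(b(r))_{r\geq0}$ of locally finite complex measures on $S$. Its norm is
\[ \|b\|=\sup_{r\geq0,\,j\in\Z}\int_{S_j}e^{r\Re\si}W(r|\si|)\,|b(r)|(d\si),\qquad
W(y)=\begin{cases}1,&y\leq2,\\ \varpi,&y>2.\end{cases} \]
We need two variants. The norm $\|b\|_+$ has an additional factor $|\si|^{1/2}$ in the integrand, and $\|b\|_-$ omits the factor $e^{r\Re\si}$. The function associated with $b$ is
\[ \Psi[b](t,r)=\ve\int_Se^{N\si(t+r)}\varphi(\si r)\,b(r)(d\si). \]
Define the spectrum $\T_m(b_1,\dots,b_m)$ by
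\[ \int f\,d\T_m(b_1,\dots,b_m)(r)=\ve^{m-1}g_m\int_0^\infty\!\!\int_{S^m}f(\si)\,J\,E(\si;r,s)\prod_{i}b_i(s)(d\si_i)\,ds \]
for $f\in C_c(S)$, and put $\T(b)=\sum_m\T_m(b,\dots,b)$. We call $b=\T(b)$ the \emph{frequency problem}.

For $\mu>0$ let $\mu_*$ denote the push-forward of measures under $\si\mapsto\mu\si$. Replacing $b(r)$ by $\mu_*b(\mu r)$ commutes with $\T$ and replaces $\Psi[b](t,r)$ by $\Psi[b](\mu t,\mu r)$.

Split $\T_3=\T^0+\T^1$, where $\T^0$ is the part of the integral with $(z_i)\in\Omega$ and $r|\si|\leq2$. In this part $r<s$, so $E=1$.

\begin{lem}\label{lem:multi}
As multilinear maps,
\[ \|\T^0\|\leq C\ka,\qquad\|\T^1\|\leq\gamma,\qquad\|\T_m\|\leq\gamma^m\quad(m\geq5). \]
The same bounds hold with $\|\cdot\|_-$ throughout. They also hold with $\|\cdot\|_+$ for the output and for one argument. All remain true when the integrand is replaced by its absolute value.
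\end{lem}

\begin{proof}
Fix $r$ and an output shell $S_j$. By Lemma \ref{lem:kernel}(a),
\[ |E|\leq2,\qquad |E|e^{r\Re\si}\leq2\prod_ie^{s\Re\si_i}, \]
so the exponential weights are accounted for. The weights $W$ of the arguments cost at most $\varpi^{-m}$. Outside $\Omega$, parts (a) and (c) give
\[ \ve^{m-1}|g_mJ|\leq C^m\ka\,q^{m(\ka-2)}\frac{B^2}{|\si|s^2}. \]

We use the two factors $B$ separately. Since $|z_i|\leq|z|\leq m\max_i|z_i|$, part (b) implies
\[ B\cdot(|\si|/|\si_i|)^{1/2}\leq C^m\min(|z|^3,|z|^{1/2})\qquad\text{for each }i. \]
This absorbs the extra weight in $\|\cdot\|_+$. Moreover $|\si|$ is comparable to $L^j$, and
\[ \int_0^\infty\min\big((L^js)^3,(L^js)^{1/2}\big)\frac{ds}{L^js^2}\leq C. \]
The second factor $B$ pays for the integration in the $\si_i$. Indeed, the largest $\si_i$ lies in one of at most $Cm$ shells. Each of the others comes with a factor $\Phi_*(|\si_i|s)$, and $\sum_{j'}\sup_{S_{j'}}\Phi_*(|\cdot|s)\leq C$ uniformly in $s$. Thus the contribution from outside $\Omega$ is at most $C^m\ka\,\varpi^{-m}q^{m(\ka-2)}\leq\gamma^m$.

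In $\Omega$ we have $W(|z_i|)=1$ and $\ve^2|J|\leq C\ka B^2/(|\si|s^2)$, so the same argument gives the bound $C\ka$. If in addition $r|\si|>2$, the output weight improves this to $C\ka\varpi\leq\gamma/2$.
\end{proof}

Consequently $\T$ is analytic on any ball of radius $\ka^C$, once $d$ is large.

\subsection{Correspondence of solutions}
Two measures on $P$ are \emph{equivalent} if they agree on all functions holomorphic near $P$. For spectra we write $b\sim b'$ if, for every $r$, the difference $b(r)-b'(r)$ has the form $\sum_j(L^j)_*\pi_j$ with each $\pi_j$ a measure on $P$ equivalent to $0$. Since the integrand of $\Psi$ is holomorphic in $\si$, equivalent spectra give the same function.

\begin{prop}\label{prop:corr}
Suppose $\|b\|\leq\ka^C$ and $b\sim\T(b)$. Then $\Psi[b]$ is a regular solution of \eqref{eq:main} in $\{N(t+r)<r\}$, a neighborhood of $\Gamma$, and $|\Psi[b]|\leq e^{-cd}$ there. Furthermore,
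\begin{equation}\label{eq:axis}
\lim_{r\to0}r^{-\ell}\Psi[b](t,r)=\ve c_0\int_S\si^\ell e^{N\si t}\,b(0)(d\si).
\end{equation}
\end{prop}

\begin{proof}
In the stated region $|e^{N\si(t+r)}|e^{-r\Re\si}\leq1$. Summing over shells with Lemma \ref{lem:kernel}(a) gives $|\Psi[b]|\leq\ve\varpi^{-1}e^{o(\ka)}\|b\|\leq e^{-cd}$, because $q>\eta$. On compact subsets the exponential factor decays exponentially in $|\si|$. Together with $|\varphi(z)|\lesssim|z|^\ell$, this shows that $w=r^{-\ell}\Psi[b]$ and all its $t$-derivatives are locally bounded.

The source $\Lambda r^{-2}\sum_m g_m\Psi[b]^m$ is a superposition of sources of the type considered in \eqref{eq:green}. The superposition of the corresponding solutions is $\Psi[\T(b)]$. Both converge absolutely by Lemma \ref{lem:multi}, so Fubini's theorem gives
\[ (\partial_t^2-\Delta)\big(r^{-\ell}\Psi[\T(b)]\big)=\mathcal G(x,w) \]
in the sense of distributions on the corresponding region of $\R^{1+D}$. Since $\Psi[\T(b)]=\Psi[b]$, the function $w$ solves \eqref{eq:w}. Write the equation as $(\partial_t^2+\Delta)w=2w_{tt}-\mathcal G(x,w)$. Elliptic regularity, applied inductively to all $\partial_t^nw$, shows that $w$ is smooth.

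Finally, $E\to1$ as $r\to0$. Dominated convergence applied to $\Psi[\T(b)]$ gives \eqref{eq:axis}.
\end{proof}

The same proof yields two further statements. If $h\sim\T'(b)h+h_0$, then $r^{-\ell}\Psi[h]$ solves the linearization of \eqref{eq:w} with source $(\partial_t^2-\Delta)(r^{-\ell}\Psi[h_0])$. If only $\|\cdot\|_-$ is finite, the conclusions hold in the interior of $\Gamma$.

\section{Existence of the discretely self-similar solution}

\subsection{The approximate solution}
Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,3]$ and vanishes on $[4,\infty)$. Fix also a continuous function $\tilde\chi(\si)\in[0,1]$ of $|\si-1|$ that equals $1$ on $P$ and vanishes for $|\si-1|\geq\frac15$. To a sequence of measures $\pi_j$ on $P$ we associate the spectrum
\[ [\pi_j](r)=\sum_{j\in\Z}\vs^j\chi(L^jr)\,(L^j)_*\pi_j . \]
Then $\|[\pi_j]\|\leq C\sup_j\|\pi_j\|$ and $\|[\pi_j]\|_+\leq C\sup_jL^{j/2}\|\pi_j\|$. Our approximate solution is $b_0=[\delta_1]$, built from the constant sequence.

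For a spectrum $h$ put $h_j(s)=(L^{-j})_*h(L^{-j}s)$. Define measures $\pi_j(h)$ on $P$ by
\[ \int f\,d\pi_{j+1}(h)=\frac{3\vs^j}{J_*}\int_1^{3/2}\!\!\int_S f\Big(\frac{\si+2}L\Big)\tilde\chi(\si)J(\si,1,1;s)\,h_j(s)(d\si)\,ds, \]
and let $\M h=[\pi_j(h)]$. The operator $\M$ has norm at most $C\ka$ for both $\|\cdot\|$ and $\|\cdot\|_+$.

\begin{lem}\label{lem:rem}
Let $\NN(h)=\T(b_0+h)-[\delta_{3/L}]-\M h$. Then $\|\NN(0)\|\leq C\gamma$. For $\|h\|\leq1$, the derivative $\NN'(h)$ has operator norm at most $C\ka(\gamma+\|h\|)$ with respect to both $\|\cdot\|$ and $\|\cdot\|_+$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:multi} it suffices to compare $\T^0(b_0,b_0,b_0)$ with $[\delta_{3/L}]$, and $3\T^0(h,b_0,b_0)$ with $\M h$.

In $\Omega$, two frequencies taken from $b_0$ must equal the same power $L^j$. Moreover $L^js\in[1,\frac32]$, and the remaining frequency lies in $L^jP$. So $\chi(L^js)$ and $\tilde\chi$ equal $1$ there. Also $\chi(L^{j+1}r)=1$ whenever the output frequency satisfies $r|\si|\leq2$. Since $\ve^2g_3=\vs/J_*$, the expressions to be compared agree on the domain of integration of $\T^0$.

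What remains of $[\delta_{3/L}]$ and $\M h$ either comes from outside $\Omega$ or has $r|\si|>2$. In both cases $r|\si|\leq5$ and $W(|z_i|)=1$. By Lemma \ref{lem:kernel}(c) and the definition of $W$, these parts have size at most $C\ka(q^{3\ka}+\varpi)\leq\gamma$.
\end{proof}

\subsection{Coordinates near a peak}
Let $Z$ be the space of triples $\xi=(c,c',\omega)$, where $c,c'\in\C$ and $\omega$ is a measure on $P$, with the sum norm. Such a triple acts on functions holomorphic near $P$ by
\[ \langle\xi,f\rangle=cf(1)+c'f'(1)+\int_Pf[1,1,\si]\,\omega(d\si), \]
where square brackets denote divided differences. This is modeled on the L\'evy--Khintchine representation.

The functional $\langle\xi,\cdot\rangle$ is represented by a measure $\iota\xi$ on $P$, linear in $\xi$, with $\|\iota\xi\|\leq\ka^C\|\xi\|$. To define it, use Cauchy's formula on $|\zeta-1|=\theta/2$ for $f'(1)$, and also for $f[1,1,\si]$ when $|\si-1|\leq\theta/4$. Use the defining quotient for $f[1,1,\si]$ when $|\si-1|\geq\theta/8$. Then combine the two by a continuous partition of unity in $|\si-1|$.

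Conversely, by Taylor's formula any measure $\pi$ on $P$ is equivalent to $\iota\xi$ with
\[ \xi=\Big(\int d\pi,\ \int(\si-1)\,d\pi,\ (\si-1)^2\pi\Big). \]
Let $\Pi_jh$ be this triple for $\pi=\pi_j(h)$, so that $\M h\sim[\iota\Pi_jh]$.

\begin{lem}\label{lem:model}
Let $a(\si)=(\si+2)/3$, and define $A:Z\to Z$ by
\[ A(c,c',\omega)=\Big(3c+3M'(1)c'+3\!\int\! M[1,1,\si]\,d\omega,\ \ c'+\!\int\! M[1,\si]\,d\omega,\ \ \tfrac13a_*(M\omega)\Big). \]
There is a linear map $\mathcal D$ from $Z$ to measures on $P$, of norm at most $\ka^C|L-3|$, such that
\[ \M[\iota\xi_j]\sim[\iota A\xi_{j-1}]+[\mathcal D\xi_{j-1}]. \]
The operator $A$ is triangular. Its diagonal entries are $3$, $1$ and an operator of norm at most $\frac12$, and its other entries have norm at most $\ka^C$.
\end{lem}

\begin{proof}
For $h=[\iota\xi_j]$ and $f$ holomorphic near $P$, the definition of $\pi_{j+1}$ gives
\[ \int f\,d\pi_{j+1}(h)=\Big\langle\xi_j,\ 3M(\si)f\Big(\frac{\si+2}L\Big)\Big\rangle . \]
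For $\si\in P$, the points $(\si+2)/L$ and $a(\si)$ lie in $P$ at distance at least $\theta/4$ from $\partial P$. By Cauchy's formula on $\partial P$, replacing $L$ by $3$ changes the functional by a measure $\mathcal D\xi_j$ with the stated bound.

The Leibniz rule for divided differences gives
\[ (3M\cdot f\circ a)[1,1,\si]=3M[1,1,\si]f(1)+M[1,\si]f'(1)+\tfrac13M(\si)f[1,1,a(\si)]. \]
Hence $\langle\xi,3M\cdot f\circ a\rangle=\langle A\xi,f\rangle$. The bounds follow from $|M|\leq\frac32$ on $P$ and Cauchy's estimates on the disc $|\si-1|\leq\theta/2$.
\end{proof}

The entries $3$ and $1$ will correspond to time translation and scaling.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Put $\alpha=3/L-1$ and assume $|\alpha|\leq\gamma^{1/2}$. We work with spectra satisfying $b(r)=\vs L_*b(Lr)$. This class is preserved by $\T$ and $\M$, it contains $[\pi]$ for constant sequences, and on it $\Pi_j=\Pi$ is independent of $j$.

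Seek $b=b_0+[\iota\xi]+e$ with $\xi=(c,0,\omega)$. The measure $\delta_{3/L}-\delta_1$ is equivalent to $\iota(0,\alpha,\alpha^2\delta_{1+\alpha})$. By Lemma \ref{lem:model}, we therefore have $b\sim\T(b)$ provided that
\begin{align}
\xi&=A\xi+\Pi e+(0,\alpha,\alpha^2\delta_{1+\alpha}),\label{eq:xi}\\
e&=[\mathcal D\xi]+\NN([\iota\xi]+e).\label{eq:e}
\end{align}

Given $e$, the third component of \eqref{eq:xi} determines $\omega$, and then the first determines $c$. The resulting $\xi$ is affine in $e$, with $\|\xi\|\leq\ka^C(\|e\|+\alpha^2)$. By Lemma \ref{lem:rem}, the right side of \eqref{eq:e} is then a contraction of the ball $\|e\|\leq\gamma^{3/4}$. Let $e$ be its fixed point. All operations commute with complex conjugation of measures combined with $\si\mapsto\bar\si$. Hence $\Psi[b]$ and the second component of \eqref{eq:xi} are real.

That second component is the only equation left, and it has the form
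\begin{equation}\label{eq:alpha}
\alpha+O(\ka^C\gamma^{3/4})=0 .
\end{equation}
Its left side is continuous in $\alpha$. To see this, start the iteration at $e=0$. For each $r$, every iterate depends continuously on $\alpha$ when tested against $C_c(S)$. Indeed, this property is preserved by each operation: all kernels and cutoffs in $\T$, $\M$, $\iota$, $\mathcal D$ are continuous in the frequencies and in $L$, and the proof of Lemma \ref{lem:multi} supplies uniform majorants. The iterates converge in norm, uniformly in $\alpha$, so the limit has the same property.

The left side of \eqref{eq:alpha} has opposite signs at $\alpha=\pm\gamma^{1/2}$. We thus obtain $L$ with $|L-3|\leq4\gamma^{1/2}$ and a spectrum $b_*\sim\T(b_*)$ with
\begin{equation}\label{eq:close}
\|b_*-b_0\|\leq\ka^C\gamma^{3/4}.
\end{equation}
Proposition \ref{prop:corr} gives all the claims about $\psi_*=\Psi[b_*]$, with $R=1+1/N$, except the last.

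For the last, let $y>0$ be the least number with $L^{iy}=\vs$. Use \eqref{eq:axis} and the symmetry of $b_*$ to unfold the integral:
\[ \int_{-L}^{-1}|t|^{\ell+iy}w_*(t,0)\frac{dt}{|t|}=\ve c_0N^{-\ell-iy}\,\Gamma(\ell+iy)\int_{S_0}\si^{-iy}\,b_*(0)(d\si). \]
By \eqref{eq:close}, the last integral is $1+o(1)$. So $|t|^\ell w_*(t,0)$, as a periodic function of $\log|t|$, has a nonzero Fourier coefficient of nonzero frequency.
\end{proof}

\section{Absence of instabilities}

Let $V=\partial_w\mathcal G(x,w_*)$ and $\mathcal L=\partial_t^2-\Delta-V$. By finite speed of propagation and standard local theory for \eqref{eq:w}, the \emph{period map}
\[ \mathcal R:w[-1]\mapsto\vs\,w[-1/L] \]
is defined and smooth near $w_*[-1]$ in $\HH$. The points $u_\mu=w_*[-\mu]$ with $\mu$ near $1$ are fixed by $\mathcal R$. Put $\bR=\mathcal R'(u_1)$. The two symmetries give
\[ e_0=\partial_\mu u_\mu|_{\mu=1},\quad\bR e_0=e_0,\qquad e_1=(\partial_tw_*)[-1],\quad\bR e_1=Le_1 . \]
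Both vectors are nonzero, because $|t|^\ell w_*(t,0)$ is periodic in $\log|t|$ and not constant.

Apply the energy estimate in $\Gamma$ to the spatial derivatives of order $k-1$ of a solution of $\mathcal Lv=0$. After rescaling, it gives
\[ \|\bR^nu\|_\HH\leq C'L^{-n(k-d/2)}\|u\|_\HH+C_n\|u\|_{H^{k-1}\times H^{k-2}}, \]
with $C'$ independent of $n$. The embedding into the weaker space is compact. By Hennion's theorem \cite{Hen}, such an inequality implies that the essential spectral radius of $\bR$ is at most $L^{-(k-d/2)}$, which is less than $L^{-1}$.

We may therefore choose $\varrho\in(L^{-1/2},L^{-1/3})$ so that $\bR$ has no spectrum on the circle of radius $\varrho$. The Riesz projection $\bP$ for the spectrum outside this circle has finite rank.

\begin{prop}\label{prop:rank}
The range of $\bP$ is spanned by $e_0$ and $e_1$.
\end{prop}

The frequency problem only sees perturbations of a special form. We first control those, and then use a density argument. Let $\mathcal F$ be the span of the functions $e^{\zeta t}f(x)$ with $\zeta\geq N$ and $f\in C_c^\infty(\R^D)$ radial.

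\begin{lem}\label{lem:forced}
There is a subspace $\mathcal F_0\subset\mathcal F$ of codimension at most $2$ with the following property. For $F\in\mathcal F_0$, the equation $\mathcal Lv=F$ has a distributional solution in the interior of $\Gamma$ with
\[ |v|\lesssim e^{t/3}\quad(t\leq-1),\qquad r^\ell|v|\lesssim|t|^{1/2}\quad(t\geq-1). \]
\end{lem}

\begin{proof}
Let $X_+$ be the space of spectra supported in $\Re\si\geq\frac12$ with $\|\cdot\|_+<\infty$. Adding elements of $S$ increases the real part. So $X_+$ is preserved by $\T'(b_*)$, by $\M$, and hence by $\NN'(b_*-b_0)$. Also $\Pi_jh=0$ for $h\in X_+$ and $j\leq0$.

We can write $e^{\zeta t}(\zeta^2-\Delta)^{-1}f=r^{-\ell}\Psi[\beta(r)\delta_{\zeta/N}]$, where $|\beta(r)|\lesssim e^{-2\zeta r}$. Thus each $F\in\mathcal F$ equals $(\partial_t^2-\Delta)(r^{-\ell}\Psi[h_F])$ with $h_F\in X_+$ depending linearly on $F$.

We solve for $e\in X_+$ and $\xi_j=(c_j,c_j',\omega_j)$, $j\geq0$, with $\xi_j=0$ for $j<0$:
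\begin{align*}
\xi_j&=A\xi_{j-1}+\Pi_je\quad(j\geq1),\qquad\omega_0=0,\\
e&=[\mathcal D\xi_{j-1}]+\NN'(b_*-b_0)\big([\iota\xi_j]+e\big)+h_F .
\end{align*}
We have $\|\Pi_je\|\leq\ka^CL^{-j/2}\|e\|_+$ and $\frac12<L^{-1/2}<1<3$. So we solve the first line for $\omega_j$ forward from $j=0$, and then for $c_j'$ and $c_j$ backward from $j=\infty$. This defines $(\xi_j)$ linearly in $e$, with
\[ \sup_jL^{j/2}\|\xi_j\|\leq\ka^C\|e\|_+ . \]
By \eqref{eq:close} and Lemmas \ref{lem:rem} and \ref{lem:model}, the second line is then solved by a Neumann series.

Let $\mathcal F_0$ be the common kernel of the two linear functionals $F\mapsto c_0$ and $F\mapsto c_0'$. For $F\in\mathcal F_0$ we have $\xi_0=0$, so the recursion for $\xi_j$ holds for all $j\in\Z$. Hence $h=[\iota\xi_j]+e$ satisfies $h\sim\T'(b_*)h+h_F$, and $v=r^{-\ell}\Psi[h]$ solves $\mathcal Lv=F$.

In $\Gamma$ we have $|e^{N\si(t+r)}|e^{-r\Re\si}\leq e^{t\Re\si}$. Therefore
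\[ |v|\lesssim\sum_{j\geq0}L^{j\ell}e^{tL^j/3},\qquad r^\ell|v|\lesssim\sum_{j\geq0}L^{-j/2}\min\big((L^jr)^3,(L^jr)^{-1}\big)\lesssim r^{1/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
It suffices to show that $\bP$ has rank at most $2$. Consider smooth radial functions $F$ on $\Gamma$ for which
\[ |F|_*=\max_{|\beta|\leq k}\sup_\Gamma e^{-t}|\partial_{t,x}^\beta F|<\infty . \]
If $\mathcal Lv=F$, then $v_n=\vs^nv[-L^{-n}]$ satisfies $v_{n+1}=\bR v_n+F_n$, where $F_n$ is the Duhamel term over one period. By scaling, $\|F_n\|\lesssim L^{-n}|F|_*$ for $n\geq0$, and $\|F_n\|/|F|_*$ decays faster than any exponential as $n\to-\infty$.

The \emph{retarded solution} is the one with $v_n=\sum_{j<n}\bR^{n-1-j}F_j$. It satisfies
\begin{equation}\label{eq:Xi}
v_n=\bR^n\Xi(F)+O(\varrho^n)\quad(n\to\infty),\qquad\Xi(F):=\sum_{j\in\Z}\bR^{-1-j}\bP F_j ,
\end{equation}
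and $\Xi$ is continuous with respect to $|\cdot|_*$.

\emph{The map $\Xi$ sends $\mathcal F$ onto $\rg\bP$.} Let $u\in\HH$ be smooth, and let $v$ solve $\mathcal Lv=0$ with $v[-1]=u$. Multiply $v$ by a smooth function of $t$ that vanishes for $t\leq-\frac9{10}$ and equals $1$ for $t\geq-\frac12$. The product is the retarded solution for a smooth source $F$ supported in $-1\leq t\leq-\frac12$, and $\Xi(F)=\bP u$.

Extend $F$ to a radial element of $C_c^\infty((-2,0)\times\R^D)$. Then $e^{-Nt}F$ is a smooth function of $(e^t,x)\in[0,1]\times\R^D$. Approximate it in $C^k$ by polynomials in $e^t$ and $|x|^2$ times a fixed cutoff in $x$. This approximates $F$ in $|\cdot|_*$ by elements of $\mathcal F$. So $\Xi(\mathcal F)$ is dense in the finite-dimensional space $\rg\bP$, and hence equals it.

\emph{The map $\Xi$ vanishes on $\mathcal F_0$.} We first check that the solution $v$ of Lemma \ref{lem:forced} is the retarded one. Given a test function $\phi$ supported in the interior of $\Gamma$, let $\phi^*$ solve $\mathcal L\phi^*=\phi$ and vanish near $t=0$. Its support lies in a strictly smaller cone. By the discrete scale invariance of $V$, its energy grows at most polynomially as $t\to-\infty$. Both solutions decay faster than any power of $|t|$, so both satisfy $\int v\phi=\int F\phi^*$. They therefore coincide.

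For $u\in\HH$ let $v^u$ solve $\mathcal Lv^u=0$ with $v^u[-1]=u$. Let $\|u\|_\flat$ be the integral of $r^\ell|v^u|$ over $\Gamma\cap\{-1\leq t\leq-1/L\}$. This is a norm, and $\|u\|_\flat\lesssim\|u\|_\HH$. Lemma \ref{lem:forced} and Duhamel's formula give $\|v_n\|_\flat\lesssim L^{-n/2}$. By \eqref{eq:Xi} and the equivalence of norms on $\rg\bP$, we get $\|\bR^n\Xi(F)\|\lesssim\varrho^n$. All eigenvalues of $\bR$ on $\rg\bP$ have modulus greater than $\varrho$, so $\Xi(F)=0$.

Since $\mathcal F_0$ has codimension at most $2$, the proposition follows.
\end{proof}

The passage to nonlinear stability follows the Lyapunov--Perron scheme with variation of the blowup time from \cite{Don}. We adapt it to a periodic orbit.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Write $\mathcal R(u_\mu+v)=u_\mu+\bR v+\mathbf N_\mu(v)$. Then $\mathbf N_\mu(0)=0$ and $\|\mathbf N_\mu'(v)\|\lesssim|\mu-1|+\|v\|$. For $\mu$ near $1$ and small $y\in\ker\bP$, the equation
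\[ v_n=\bR^ny+\sum_{0\leq j<n}\bR^{n-1-j}(1-\bP)\mathbf N_\mu(v_j)-\sum_{j\geq n}\bR^{n-1-j}\bP\,\mathbf N_\mu(v_j) \]
defines a contraction in the norm $\sup_{n\geq0}\varrho^{-n}\|v_n\|$. Its solution gives an orbit $u_\mu+v_n$ of $\mathcal R$ with $\|v_n\|\lesssim\varrho^n\|y\|$. Moreover $v_0=y+\mathbf h(\mu,y)$, where $\mathbf h$ is continuous, takes values in $\rg\bP$, and satisfies $\|\mathbf h\|\lesssim(|\mu-1|+\|y\|)\|y\|$.

For small $T$ let
\[ \mathbf U(T)=\big((1+T)^\ell f_0((1+T)\,\cdot),\ (1+T)^{\ell+1}f_1((1+T)\,\cdot)\big). \]
This is a continuous curve in $\HH$. Taylor expansion of the unperturbed data gives
\[ \mathbf U(T)-u_\mu=Te_1+(T-\mu+1)e_0+O\big(\delta+T^2+|\mu-1|^2\big). \]
We want to solve
\[ \bP(\mathbf U(T)-u_\mu)=\mathbf h\big(\mu,(1-\bP)(\mathbf U(T)-u_\mu)\big). \]
By Proposition \ref{prop:rank}, this is a system of two real equations of the form $(T,\mu-1)=O(\delta+T^2+|\mu-1|^2)$, with a continuous right side. Brouwer's theorem provides a solution of size $O(\delta)$.

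For this choice of $T$ and $\mu$, the solution $w$ exists up to time $T$ in the cone with tip $(T,0)$. At the times given by $T-t=(1+T)L^{-n}$ it satisfies $w[t]_T=\vs^n(u_\mu+v_n)$, with $\|v_n\|\lesssim\delta\varrho^n$. Local well-posedness over one period gives the same bound at intermediate times. Since $\varrho<L^{-1/3}$, the theorem follows after renaming $\mu/(1+T)$ as $\mu$.
\end{proof}

\section{The ground state}

We now prove Theorem \ref{thm:ground}. Let $\vs=1$ and $L=3$. In this section we use spectra supported on $(0,\infty)$ that satisfy $b(r)=\mu_*b(\mu r)$ for all $\mu>0$. We call them \emph{invariant}. Two examples are
\[ \bn=\frac{d\si}\si,\qquad\bm=1_{\{\si r\leq2\}}\frac{d\si}\si . \]
For invariant $b$, the measure $\T(b)(0)$ is a multiple $\tau(b)\bn$ of $\bn$. Likewise $\T^0(b_1,b_2,b_3)=Q(b_1,b_2,b_3)\bm$ for a trilinear form $Q$ of norm at most $C\ka$. Moreover
\[ Q_0:=Q(\bm,\bm,\bm)=Q(\bn,\bn,\bn)=\frac1{J_*}\int_{\Omega\cap\R^3}J(z_1,z_2,z_3;1)\prod_i\frac{dz_i}{z_i}. \]
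By Lemma \ref{lem:kernel}(d),(e), we have $\ka^{-C}\leq Q_0\leq C\ka$. Put $a_0=Q_0^{-1/2}$.

\begin{lem}\label{lem:ground}
There are $a_*=a_0(1+o(1))$ and an invariant $b=\T(b)$ with $\|b-a_*\bm\|\leq\ka^C\gamma$. The function $\Psi[b]$ is the ground state.
\end{lem}

\begin{proof}
For $|a|\leq2a_0$ consider the two equations
\begin{equation}\label{eq:shoot}
b=a\bm+\T(b)-\tau(b)\bm,\qquad\tilde b=a\bn+\T(\tilde b)-\tau(\tilde b)\bn ,
\end{equation}
in the norms $\|\cdot\|$ and $\|\cdot\|_-$ respectively. In the first equation the contribution of $\T^0$ cancels. In the second it leaves a multiple of $\bm-\bn$, and $\|\bm-\bn\|_-\leq C\varpi$. By Lemma \ref{lem:multi}, both are contractions on balls of radius $\ka^C$.

The solutions $b_a$ and $\tilde b_a$ are holomorphic and odd in $a$. They differ from $a\bm$ and $a\bn$ by $O(\ka^C\gamma|a|^3)$. Both $\tau(b_a)$ and $\tau(\tilde b_a)$ equal $Q_0a^3+O(\ka^C\gamma|a|^3)$.

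By the intermediate value theorem, $\tau(b_{a_*})=a_*$ for some $a_*=a_0(1+o(1))$. Then $b=b_{a_*}$ solves $b=\T(b)$. By Proposition \ref{prop:corr}, $\Psi[b]$ is a self-similar solution that is regular in $\Gamma$.

This $b$ also solves the second equation in \eqref{eq:shoot}, so $a_*$ is a zero of $p(a)=a-\tau(\tilde b_a)$. By Rouch\'e's theorem, the even function $p(a)/a$ has exactly two zeros in $|a|<\frac32a_0$. Hence $p(a)\neq0$ for $0<a<a_*$.

For such $a$ we have $\tilde b_a=p(a)\bn+\T(\tilde b_a)$, and $\Psi[\bn]$ solves the linear part of \eqref{eq:main}. So $\Psi[\tilde b_a]$ is a self-similar solution, regular in the interior of $\Gamma$. Since $\tilde b_a(0)=a\bn$, formula \eqref{eq:axis} shows that its coefficient $\lim_{\rho\to0}\rho^{-\ell}f(\rho)$ is a fixed positive multiple of $a$. A regular solution of the profile equation is determined by this coefficient. It therefore remains to show that $\Psi[\tilde b_a]$ is not smooth at $\rho=1$.

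The mass of $\T(\tilde b_a)(1)$ on $S_j$ equals the mass of $\T(\tilde b_a)(3^j)$ on $S_0$. This tends to $0$ as $j\to\infty$ by dominated convergence, since $E\to0$ as $r\to\infty$. Also $\varphi(\si)\sim(e/\si)^\ka$ as $\si\to\infty$. Hence, for an integer $n>\ka$ and some $c_n>0$,
\[ \partial_t^n\Psi[\tilde b_a](t,1)=\big(c_np(a)+o(1)\big)|1+t|^{\ka-n}\qquad\text{as }t\uparrow-1 . \]
This is unbounded, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
Let $b$ be as in Lemma \ref{lem:ground}, and let $\Re\la>0$. For invariant $h$ we have $\T'(b)(\si^\la h)=\si^\la\T_\la h$. Here $\T_\la$ is obtained from $\T'(b)$ by inserting the factor $(\si_1/\si)^\la$, where $\si_1$ is the frequency of $h$. This factor has modulus at most $1$. So Lemma \ref{lem:multi} applies and gives
\[ \T_\la h=3a_*^2Q_\la(h)\bm+\mathcal E_\la h,\qquad\|\mathcal E_\la\|\leq\ka^C\gamma . \]
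The functional $Q_\la(h)$ is $Q(h,\bm,\bm)$ with the same factor inserted. Both $Q_\la$ and $\mathcal E_\la$ are holomorphic in $\la$.

By Lemma \ref{lem:kernel}(d), the integral defining $Q_0$ concentrates at $z_1=z_2=z_3=\frac43$ as $d\to\infty$. Hence $Q_\la(\bm)/Q_0\to3^{-\la}$ locally uniformly in $\la$, and uniformly in $\ell\geq d^2$.

The spectrum $h_\la=(1-\mathcal E_\la)^{-1}\bm$ satisfies $h_\la=\T_\la h_\la$ whenever
\[ 3a_*^2Q_\la(h_\la)=1 . \]
The left side converges locally uniformly to $3^{1-\la}$. By Hurwitz's theorem, for large $d$ this equation has a root within distance $\delta$ of each of the prescribed points.

For such a root, $\Psi[\si^\la h_\la]$ solves the linearized equation and has the form $|t|^{-\la}u(\rho)$. It is regular in $\Gamma$, because the factor $\si^\la$ does not affect the proof of Proposition \ref{prop:corr}. It is nonzero by \eqref{eq:axis}, since $h_\la(0)=(1+o(1))\bn$ and $\Gamma(\ell+\la)\neq0$.
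\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:kernel}}
Put $\beta=2\ka/\nu\leq1/\ka$ and
\[ H(z)=\int_0^{1/z}\frac{2\,du}{1+\sqrt{1+\beta^2u^2}},\qquad\Phi(z)=\frac{e^{1-H(z)}}z,\qquad B=\Big|\frac{\Phi(z_1)\cdots\Phi(z_m)}{\Phi(z)}\Big| . \]
The large-order expansions of $I_\nu(\nu\,\cdot)$ and $K_\nu(\nu\,\cdot)$ hold uniformly in $|\arg|\leq\pi/4$, see \cite[\S10.41]{NIST}. In our notation they state that, uniformly for $z\in S$,
\begin{equation}\label{eq:debye}
\varphi(z)=\frac{\Phi(z)^\ka\,(1+O(\nu^{-1}))}{(1+\beta^2z^{-2})^{1/4}},\qquad
\tilde\varphi(z)=\frac{\Phi(z)^{-\ka}\,(1+O(\nu^{-1}))}{(1+\beta^2z^{-2})^{1/4}} .
\end{equation}
The denominators have modulus at least $1$.

\emph{Parts (a) and (b).} Directly from the integral, $H(z)=H(|z|)(1+O(\theta))$ on $S$, and $\Re H$ decreases along rays in $S$. Also $H(y)\geq10\log(1/y)-C$ for $y>0$. Define
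\[ \Phi_*(y)=y^{-1}\exp\big(1-(1-C_1\theta)H(y)\big) \]
with a large absolute constant $C_1$. Then $\Phi_*\leq C\min(y^3,y^{-1})$. As $d\to\infty$, both $\Phi$ and $\Phi_*$ converge locally uniformly to $\Phi_0(y)=y^{-1}e^{1-1/y}$, whose maximum is $1$. Hence $\sup\Phi_*\to1$.

Part (a) follows from \eqref{eq:debye} and $\Lambda/(2N)\leq\ka$. For the bound on $E$, note that $(K_\nu/I_\nu)(Nz)=\pi e^{-2Nz+2\ka H(z)}(1+O(\nu^{-1}))$.

If $z_1$ has the largest modulus, then $H(|z|)\leq H(|z_1|)\leq H(|z_2|)$. So $\Re(H(z)-H(z_1))\leq C\theta H(|z_2|)$, and
\begin{equation}\label{eq:crude}
B\leq\Big|\frac z{z_1}\Big|\prod_{i\geq2}\Phi_*(|z_i|).
\end{equation}
This proves (b).

\emph{The limiting kernel.} For positive $z_i$ let $B_0=\prod_i\Phi_0(z_i)/\Phi_0(z)$. Put $p_i=z_i/z$ and $\Sigma=\sum_i1/p_i$. Maximizing over $z$ with the $p_i$ fixed gives
\[ \max_zB_0=\frac{(m-1)^{m-1}}{(\Sigma-1)^{m-1}\prod_ip_i},\qquad\text{attained only at }z=\frac{\Sigma-1}{m-1}. \]
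Since $\sum_ip_i=1$, we have $\Sigma\geq m^2$, and so $\Sigma-1\geq(1-m^{-2})\Sigma$. Maclaurin's inequality for the numbers $1/p_i$ gives $(\Sigma/m)^{m-1}\geq1/(m\prod_ip_i)$. Therefore
\begin{equation}\label{eq:max}
B_0\leq\frac{m^m}{(m+1)^{m-1}},
\end{equation}
with equality only when all $z_i=(m+1)/m$. For $m=3$ the right side is $\frac{27}{16}=\eta^{-2}$. For $m=5,7,9$, its product with $\eta^{m-1}$ is less than $0.85$, $0.66$ and $0.48$ respectively.

\emph{Parts (c) and (d).} When $m=3$ and $\frac12\leq|z_i|\leq2$, the logarithm of $\prod_i\Phi(z_i)/\Phi(z)$ differs from $\log B_0(|z_1|,|z_2|,|z_3|)$ by $O(\theta+\beta^2)=O(\ka^{-2})$. This gives (d) and the second assertion of (c).

For $m\geq11$ we have $m\eta^{m-1}<1$. So (b) yields $\eta^{m-1}B\leq q^m$ for some fixed $q<1$ and all large $d$.

For $m\leq9$, consider a sequence with $d\to\infty$ along which $\liminf B>1$. By \eqref{eq:crude}, the moduli $|z_2|,\dots,|z_m|$ stay in a compact subset of $(0,\infty)$. The largest modulus $|z_1|$ is bounded too, since otherwise $|z/z_1|\to1$ along a subsequence and $\liminf B\leq1$. So a subsequence converges to a positive point, where the limit of $B$ is $B_0$. By \eqref{eq:max} and its case of equality, $\eta^{m-1}B$ stays bounded away from $1$ for $m=5,7,9$, and also for $m=3$ outside $\Omega$. Increasing $q$ completes the proof of (c).

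\emph{Part (e).} The bounds on $J_*$ follow from (d) by Laplace's method. For positive $\si_1,\si_2,\si_3$, the substitution $y=1/s$ turns the following into a Gamma integral:
\[ \int_0^\infty\frac\ka{\si s^2}B_0(\si_1s,\si_2s,\si_3s)^\ka\,ds=\frac{C_\ka}{\Sigma-1}\Big(\max_sB_0\Big)^\ka , \]
where $C_\ka$ depends only on $\ka$. Both factors on the right are largest when $\si_1=\si_2=\si_3$. For $\si_1=\si_2=\si_3=1$, the interval $[1,\frac32]$ carries a fraction $1-o(1)$ of the integral. Together with (d), this gives $|M|\leq1+o(1)$ on $P$. \qed

\end{document}
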